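\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}
\usepackage[hmargin=1in,vmargin=1in]{geometry}

\renewcommand{\d}{\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\wt}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\D}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\renewcommand{\O}{\mathcal O}
\renewcommand{\P}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\I}{\mathrm i}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
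\numberwithin{equation}{section}
\allowdisplaybreaks

\title{The spectral gap of $q$-Hahn TASEP and ASEP on a ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\sloppy

\begin{abstract}
We study the $q$-Hahn TASEP and the asymmetric simple exclusion process (ASEP) on a ring of size $L$ at positive density.
For all values of the parameters, we prove that the spectral gap is asymptotically $6.509\ldots\times\sqrt A\,|J''|\,L^{-3/2}$, where $A$ is the static variance and $J$ is the current as a function of the density.
For ASEP, this is the prediction of Gwa--Spohn and Kim.
More generally, the eigenvalues whose real part is of order $L^{-3/2}$ converge after rescaling to an explicit discrete set which depends neither on the model nor on its parameters.
This confirms the KPZ scaling theory for the relaxation spectrum.

\noindent {\bf MSC classes:} 60K35, 82C22, 82B23
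\end{abstract}

\section{Introduction}

In the asymmetric simple exclusion process (ASEP), each particle tries to jump to the right with rate $1$ and to the left with rate $q\in[0,1)$, and jumps to occupied sites are suppressed.
The case $q=0$ is called TASEP.
On a ring of $L$ sites, the exponential rate of convergence to equilibrium is the spectral gap of the generator.
Using the Bethe ansatz, Dhar~\cite{Dh87} and Gwa and Spohn~\cite{GS92} found that the gap of TASEP at density $1/2$ is of order $L^{-3/2}$.
This was an early microscopic derivation of the dynamical exponent $3/2$ of the Kardar--Parisi--Zhang (KPZ) class.
Kim~\cite{K95} extended the calculation to ASEP at any density.
For TASEP, it was simplified in~\cite{GM05}, and the higher eigenvalues were computed by Prolhac in~\cite{Pr14}.
These works analyze particular solutions of the Bethe equations and take for granted, on numerical evidence, that they describe the top of the spectrum.

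Most rigorous results on the ring concern TASEP, whose Bethe equations decouple.
Its height fluctuations at times of order $L^{3/2}$ are described in~\cite{BL18,BLL26}.
Schmid and Sly proved in~\cite{SS22} that its mixing time is of order $L^{3/2}$, which bounds the gap from below.
For $q>0$, there are formulas for the transition probabilities on the ring~\cite{LSW20}, and convergence to the KPZ fixed point is known on the line~\cite{ACH24}.
The periodic directed landscape is the subject of the recent paper~\cite{ACS26}.
Since the generator is not a normal matrix, limit theorems for the process do not by themselves locate its eigenvalues.
To our knowledge, the asymptotics of the gap has not been proved for any $q>0$.

The $q$-Hahn TASEP is a discrete time particle system with three parameters, introduced by Povolotsky in~\cite{P13}.
Its Bethe eigenfunctions contain those of ASEP as a degenerate case, see~\cite{BCPS15}.
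Starting from a formula of Corwin~\cite{C15}, Vet\H o proved in~\cite{V15} that its fluctuations on $\Z$ are Tracy--Widom distributed in a range of parameters, with the scale coefficient predicted by the KPZ scaling theory~\cite{Spo14}.
According to this theory, two numbers computed from the stationary measures determine all the model dependence on large scales.
On a ring, they should determine all the slow relaxation rates.
We prove this for both models and for all values of the parameters.

The main difficulty is that for $q>0$ the Bethe equations are coupled and have exponentially many solutions, any of which might give a slowly decaying mode.
We overcome it by a probabilistic argument.
A slowly decaying eigenfunction has a small Dirichlet form, hence it correlates with a smooth function of the particle numbers in mesoscopic blocks.
The commuting transfer matrices almost fix such functions, even for complex spectral parameters where they are not stochastic.
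This determines their eigenvalues in large complex domains and reduces the Bethe equations to a scalar factorization problem.
The algebraic tools are classical: Baxter's equation~\cite{Bax72}, derived as in~\cite{PG92} (see~\cite{Man14} for higher spin), and its Wronskian form~\cite{PS99}, which was applied to ASEP in~\cite{Pr10}.

Section~\ref{s:results} defines the models and states the results.
The limiting spectrum is studied in Section~\ref{s:limit}.
Section~\ref{s:finite} contains the finite size equations and deduces the main theorems from two asymptotic statements.
Section~\ref{s:analysis} lists the steps of the asymptotic analysis as propositions.
The probabilistic estimate is proved in Section~\ref{s:test} and the remaining propositions in Section~\ref{s:prop}.

\section{Models and main results}\label{s:results}

Let $q\in[0,1)$ and $(a;q)_n=\prod_{i=0}^{n-1}(1-aq^i)$.
For $0\le\nu<\mu<1$ and $0\le j\le m$, let
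\begin{equation}\label{defphi}
\varphi_\mu(j|m)=\prod_{i=0}^{j-1}(\mu-\nu q^i)\,\frac{(\mu;q)_{m-j}}{(\nu;q)_m}\,\frac{(q;q)_m}{(q;q)_j(q;q)_{m-j}}.
\end{equation}
In the \emph{$q$-Hahn TASEP}, a particle with $m$ vacant sites in front of it advances by $j$ with probability $\varphi_\mu(j|m)$, and all particles move independently at the same time.
We put $L$ particles on a ring with $L+N$ sites and observe the gaps $\eta=(\eta_x:x\in\Z/L\Z)$, so that $\sum_x\eta_x=N$.
One step replaces $\eta_x$ by $\eta_x-j_x+j_{x-1}$, where the $j_x$ are independent with laws $\varphi_\mu(\cdot|\eta_x)$.
The transition matrix of this chain is denoted by $P_\mu$.

For \emph{ASEP}, $\eta_x\in\{0,1\}$ are the occupation variables of $N$ particles on $\Z/L\Z$, and $\mathcal L$ is the generator.
In both models, we refer to $\eta_x$ as the number of particles at site $x$.
We treat the models together by setting
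\begin{equation}\label{defFV}
\begin{aligned}
&\text{$q$-Hahn TASEP:}&&\sigma=1,&F(u)&=\frac{(\nu u;q)_\infty}{(u;q)_\infty},&V(u)&=\log\frac{(\nu u;q)_\infty}{(\mu u;q)_\infty},\\
&\text{ASEP:}&&\sigma=-q,\ \nu=-1,&F(u)&=1+u,&V(u)&=\frac{(1-q)u}{1+u}.
\end{aligned}
\end{equation}
Write $F(u)=\sum_mf(m)u^m$ and $F(u)^d=\sum_nZ_d(n)u^n$.
For the $q$-Hahn TASEP, $f(m)=(\nu;q)_m/(q;q)_m$ is bounded away from $0$ and $\infty$.
Both chains are irreducible, with stationary distribution $\pi(\eta)=\prod_xf(\eta_x)/Z_L(N)$.

\begin{definition}
The density $\rho$ ranges over $(0,\infty)$ for the $q$-Hahn TASEP and over $(0,1)$ for ASEP.
The fugacity $\alpha=\alpha(\rho)$, the variance $A$ and the current $J$ are given by
\[\rho=\frac{\alpha F'(\alpha)}{F(\alpha)},\qquad A=\alpha\frac{\d\rho}{\d\alpha},\qquad J=\alpha V'(\alpha).\]
We write $J'$ and $J''$ for derivatives with respect to $\rho$.
Unless indicated otherwise, these quantities are evaluated at $\rho=N/L$.
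\end{definition}

By an \emph{exponent} $\lambda$ we mean an eigenvalue of $\mathcal L$, or the principal logarithm of a non-zero eigenvalue of $P_\mu$.
The \emph{spectral gap} is
\[\gamma_L=\min\{-\Re\lambda:\lambda\neq0\text{ is an exponent}\}.\]
The dynamics commutes with the shift $S\psi(\eta)=\psi(\eta_{\cdot-1})$.
An exponent has \emph{momentum} $k\in(-L/2,L/2]$ if it has an eigenvector with $S\psi=e^{2\pi\I k/L}\psi$.

Let $x(r)=(\sqrt{r^2+\pi^2}-r)^{1/2}$, and let $r_*=3.5156\ldots$ be the solution of
\begin{equation}\label{rstar}
2x(r)=\frac1{2\pi}\int_\R\log\left(1+e^{r-y^2/2}\right)\d y.
\end{equation}
It is unique, because the left-hand side decreases in $r$ and the right-hand side increases.
Set
\begin{equation}\label{Estar}
E_*=\frac23x(r_*)^3+\frac1{2\pi}\int_\R\left(r_*-\frac{y^2}2\right)\log\left(1+e^{r_*-y^2/2}\right)\d y=6.509\ldots
\end{equation}

\begin{theorem}\label{thm:gap}
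Consider the $q$-Hahn TASEP with $0\le q<1$ and $0\le\nu<\mu<1$, or ASEP with $0\le q<1$.
Suppose that $L\to\infty$ and that $N/L$ converges to a point of the range of densities.
Then
\[\gamma_L=(E_*+o(1))\sqrt A\,|J''|\,L^{-3/2}.\]
In particular, $\gamma_L\sim2E_*(1-q)\sqrt{\rho(1-\rho)}\,L^{-3/2}$ for ASEP.
\end{theorem}

The other exponents of this order are described by the following set.
Its equations are those found for TASEP in~\cite{Pr14}, in different notation.

\begin{definition}\label{def:state}
For $r\in\R$ and $\theta\in[0,2\pi]$, let $z=e^{r+\I\theta}$ and
\[\zeta_n=\sqrt{-2(r+\I\theta+2\pi\I n)},\qquad n\in\Z.\]
Square roots and logarithms are principal, and for $\theta\in\{0,2\pi\}$ they are understood as limits from $\theta\in(0,2\pi)$.
For finite sets $\cP,\cH\subset\Z$, write $\sum^*=\sum_{n\in\cP}+\sum_{n\in\cH}$.
We call $(r,\theta,\cP,\cH)$ a \emph{state} if $|\cP|=|\cH|$ and
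\begin{equation}\label{state}
{\sum}^*\zeta_n=\cI(z):=\frac1{2\pi}\int_\R\log\left(1-ze^{-y^2/2}\right)\d y.
\end{equation}
Let $\Sigma\subset\Z\times\mathbb C$ consist of the pairs $(k,E)$ obtained from the states by
\[k=\sum_{n\in\cP}n-\sum_{n\in\cH}n,\qquad
E=\frac16{\sum}^*\zeta_n^3+\frac1{4\pi}\int_\R y^2\log\left(1-ze^{-y^2/2}\right)\d y.\]
\end{definition}

Let $\Sigma_L$ be the set of pairs $(k,E)$ for which
\begin{equation}\label{rescale}
\lambda=\frac{2\pi\I kJ'}L+\frac{\sqrt A\,|J''|}{L^{3/2}}\,E
\end{equation}
is a non-zero exponent with momentum $k$.

\begin{theorem}\label{thm:spectrum}
Under the assumptions of Theorem~\ref{thm:gap}, $\Sigma_L$ converges to $\Sigma$ in the following sense.
\begin{enumerate}
\item For every $C,\varepsilon>0$ and all large $L$, each $(k,E)\in\Sigma_L$ with $\Re E\ge-C$ is within distance $\varepsilon$ of $\Sigma$.
\item Each point of $\Sigma$ is a limit of points of $\Sigma_L$.
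\end{enumerate}
\end{theorem}

\begin{remark}
The first assertion assumes no bound on $k$ or on $\Im E$, so it covers the entire spectrum near the imaginary axis.
The proof does not use the completeness of the Bethe ansatz or the diagonalizability of the dynamics.
\end{remark}

\section{KPZ scaling and the limiting spectrum}\label{s:limit}

By the KPZ scaling theory, density fluctuations travel with speed $J'$ and spread in time $\tau$ over a distance of order $(\sqrt A|J''|\tau)^{2/3}$.
This distance reaches $L$ when $\tau$ is of order $L^{3/2}/(\sqrt A|J''|)$, which explains the two terms of \eqref{rescale}.

We have $J''<0$ in both models.
For ASEP, $J=(1-q)\rho(1-\rho)$ and $A=\rho(1-\rho)$.
For the $q$-Hahn TASEP,
\begin{equation}\label{series}
\rho=\sum_{n\ge1}\frac{1-\nu^n}{1-q^n}\alpha^n,\qquad J=\sum_{n\ge1}\frac{\mu^n-\nu^n}{1-q^n}\alpha^n.
\end{equation}
Hence $1-J'$ is the average of the strictly increasing sequence $(1-\mu^n)/(1-\nu^n)$ with weights proportional to $n\alpha^n(1-\nu^n)/(1-q^n)$.
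Such an average has a positive derivative in $\alpha$.

For any $(r,\theta,\cP,\cH)$, not necessarily a state, and any polynomial $\phi$, let
\begin{equation}\label{bracket}
\av\phi=\sum_{n\in\cP}\phi(\zeta_n)-\sum_{n\in\cH}\phi(-\zeta_n)-\frac1{2\pi}\int_\R\phi'(\I y)\log\left(1-ze^{-y^2/2}\right)\d y.
\end{equation}
States are defined by $\av1=\av\zeta=0$, and $E=\av{\zeta^3}/6$.
Whenever $\av1=0$, we have $\av{\zeta^2}=-4\pi\I k$.

The numbers $\pm\zeta_n$ are the zeros of $1-ze^{\zeta^2/2}$.
Call $\zeta_n$ with $n\in\cP$ and $-\zeta_n$ with $n\notin\cH$ the \emph{selected} zeros.
Integration by parts and the residue theorem give another form of \eqref{bracket}.
Take any vertical line that avoids the zeros.
Then $\av\phi$ is $\frac1{2\pi\I}\int\phi\,\d\log(1-ze^{\zeta^2/2})$ along the line, plus the sum of $\phi$ over the selected zeros on its right, minus the sum over the other zeros on its left.
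Thus, if the selected zeros are followed continuously, $\av\phi$ is locally analytic in $z\ne0$.
Near $z=1$, where two zeros collide, it is analytic in $\sqrt{z-1}$.
If $\av1=0$, then $\av\zeta$ does not vanish identically.
Indeed, as $r\to-\infty$, its real part tends to infinity if $\cP\neq\emptyset$, and it is asymptotic to $z/\sqrt{2\pi}$ otherwise.

\begin{lemma}\label{lemma:coercive}
Let $M=(1+r_+)^{5/2}+\sum^*(1+|\zeta_n|)^3$.
There are absolute constants $c,C>0$ such that
\[-\Re\left(\av{\zeta^3}+6r\av\zeta\right)\ge cM-C.\]
For $r\ge4$, the left-hand side is larger than $42$.
\end{lemma}

\begin{proof}
Let $x_n=\Re\zeta_n$ and $s=r-y^2/2$.
Since $\Re\zeta_n^2=-2r$, we have $\Re\zeta_n^3=-2x_n^3-6rx_n$, so
\begin{equation}\label{energy}
-\Re\left(\av{\zeta^3}+6r\av\zeta\right)=2{\sum}^*x_n^3+\frac3\pi\int_\R s\log\left|1-e^{s+\I\theta}\right|\d y.
\end{equation}
For $s>0$, the integrand is at least $s^2+s\log(1-e^{-s})\ge s^2-1/2$.
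For $s<0$, it is at least $-|s|e^{-|s|}$.
Hence the integral is bounded from below for $r\le1$, and for $r\ge1$ it is at least
\[\frac{16\sqrt2}{15}r^{5/2}-\sqrt{2r}-\frac2{\sqrt{2r}}.\]
This expression is increasing and exceeds $44.7$ at $r=4$, which gives the second claim.

For the first claim, note that $|\zeta_n|^2=2x_n^2+2r$.
If $x_n^2\ge1+r_+$, then $1+|\zeta_n|\le3x_n$.
Otherwise $|\zeta_n|^2\le4(1+r_+)$, and this happens for only $\O(1+r_+)$ values of $n$.
Therefore $M\le C((1+r_+)^{5/2}+\sum^*x_n^3)$.
\end{proof}

\begin{proposition}\label{prop:lowest}
For each $C$, the set $\Sigma$ has finitely many points with $\Re E\ge-C$.
The maximum of $\Re E$ over $\Sigma$ is attained exactly at $(\pm1,-E_*)$.
\end{proposition}

\begin{proof}
Complex conjugation maps states to states by $\theta\mapsto2\pi-\theta$ and $n\mapsto-1-n$, so we may assume that $\theta\in[0,\pi]$.
If $0<\theta<\pi$, or if $\theta=0$ and $r>0$, then $\Im\cI<0$.
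In the other cases, $\cI$ is real and non-zero.
Hence $\cP\neq\emptyset$ for every state.
By Lemma~\ref{lemma:coercive} and $|\zeta_n|^2=2|r+\I\theta+2\pi\I n|$, the states with $\Re E\ge-C$ form a compact set.
They are isolated, being zeros of the analytic function $\av\zeta$.
This proves the first claim.

The states with $\theta=\pi$ and $\{\cP,\cH\}=\{\{0\},\{-1\}\}$ are given by \eqref{rstar}.
By \eqref{energy}, they yield $(\pm1,-E_*)$.
States with $r\ge4$ have $\Re E<-7$ by Lemma~\ref{lemma:coercive}.
It remains to show that there is no other state with $r<4$.

For $r<4$, the inequality $\log(1+e^s)\le s_++e^{-|s|}$ gives
\begin{equation}\label{ReI}
{\sum}^*x_n=\Re\cI(z)\le\cI(-e^4)\le\frac1{2\pi}\left(\frac{32\sqrt2}3+\frac6{\sqrt8}\right)<2.74.
\end{equation}
On the other hand, $x_n\ge X(|\theta+2\pi n|)$ with $X(a)=(\sqrt{16+a^2}-4)^{1/2}$.
We have $X(\pi)>1.04$ and $X(2\pi)>1.85$.
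The function $X$ is increasing, and it is subadditive because $X(a)/a$ decreases.
Thus any two distinct indices contribute at least $X(2\pi)$ together, and \eqref{ReI} forces $|\cP|=|\cH|=1$.

Next we show that
\begin{equation}\label{ImI}
\Im\zeta_0\le\Im\cI(z)\le0.
\end{equation}
Let $w=r+\I\theta-y^2/2=-(y^2+\zeta_0^2)/2$.
In $1-e^w=-w\int_0^1e^{tw}\d t$, the integral has argument in $[0,\theta]$.
Hence $\arg(1-e^w)\ge\arg(y^2+\zeta_0^2)$, and \eqref{ImI} follows from $\int_\R\log(1+\zeta_0^2/y^2)\d y=2\pi\zeta_0$.

Let $n_1\ge n_2$ be the elements of $\cP$ and $\cH$ in some order.
The number $\Im\zeta_n$ is non-positive for $n\ge0$ and positive for $n<0$, and its modulus increases strictly with $|\theta+2\pi n|$.
By \eqref{state} and \eqref{ImI}, $n_1<0$ is impossible.
The case $n_2\ge0$ requires $n_1=n_2=0$, $\theta=0$ and $r\le0$, but then $2\zeta_0\ge0>\cI$.
So $n_1\ge0>n_2$, and \eqref{ImI} gives $\theta+2\pi n_1\ge|\theta+2\pi n_2|\ge\pi$.
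If $n_1\ge1$, then $\sum^*x_n\ge X(2\pi)+X(\pi)>2.89$, contrary to \eqref{ReI}.
Hence $n_1=0$, $n_2=-1$ and $\theta=\pi$.
\end{proof}

\section{Finite size equations and proof of the main results}\label{s:finite}

Let $q>0$, and define the vertex weights
\begin{equation}\label{weights}
\begin{aligned}
w_u(0,0|m)&=q^m-\sigma u,&w_u(0,1|m)&=1-q^m,\\
w_u(1,0|m)&=-u(\sigma-\nu q^m),&w_u(1,1|m)&=1-\nu uq^m.
\end{aligned}
\end{equation}
The transfer matrix is
\[T(u)\psi(\eta)=\sum_{b\in\{0,1\}^{\Z/L\Z}}\prod_xw_u(b_{x-1},b_x|\eta_x)\,\psi(\eta^b),\qquad\eta^b_x=\eta_x+b_{x-1}-b_x.\]
After division by $1-\sigma u$, \eqref{weights} are the weights of the stochastic higher spin six vertex model.
We use the standard consequence of the Yang--Baxter equation that $T(u)T(v)=T(v)T(u)$ for all $u,v$, see~\cite{BP18}.
Let
\[\beta(u)=\frac{F(u)}{F(qu)}=\frac{1-\nu u}{1-\sigma u},\qquad G(u)=\frac{F(u)^L}{u^N},\qquad\kappa(u)=\frac{G(u)}{G(qu)}=q^N\beta(u)^L.\]

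\begin{proposition}\label{prop:TQ}
Let $q>0$, and let $\lambda$ be an exponent with momentum $k$.
Its eigenvector $\psi$ can be chosen so that $T(u)\psi=(1-\sigma u)^Lt(u)\psi$ for all $u$, with a scalar function $t$.
There is a polynomial $Q$ of degree at most $N$ with $Q(0)=1$ such that
\begin{equation}\label{TQ}
t(u)Q(1/u)=Q(q/u)+\kappa(u)Q(1/(qu)).
\end{equation}
For the $q$-Hahn TASEP,
\begin{equation}\label{eigHahn}
e^\lambda=\frac{Q(\mu)}{Q(\nu)},\qquad e^{2\pi\I k/L}=\frac{Q(1)}{Q(\nu)}.
\end{equation}
For ASEP with $2\le N\le L-2$, provided that $Q(-1)\neq0$,
\begin{equation}\label{eigASEP}
\lambda=(1-q)\frac\d{\d u}\log\frac{Q(q/u)}{Q(1/u)}\bigg|_{u=-1},\qquad e^{2\pi\I k/L}=\frac{Q(-q)}{Q(-1)}.
\end{equation}
\end{proposition}

Proposition~\ref{prop:TQ} is proved in Section~\ref{s:prop}.
It is the starting point for the next theorem, which is the core of the paper.

\begin{theorem}\label{thm:inclusion}
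Let the parameters and the density depend on $L$ within a compact subset of their range, with $q>0$ (where $q\to0$ is allowed).
If $(k_L,E_L)\in\Sigma_L$ and $\Re E_L$ is bounded from below, then the distance of $(k_L,E_L)$ from $\Sigma$ tends to $0$.
\end{theorem}

Because of this uniformity, eigenvectors only have to be constructed for one value of the parameters.

\begin{proposition}\label{prop:free}
The second assertion of Theorem~\ref{thm:spectrum} holds for the $q$-Hahn TASEP with $q=\nu=0$ and for ASEP with $q=0$.
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:gap} and~\ref{thm:spectrum}]
For fixed $L$, the eigenvalues with a given momentum depend continuously on the parameters.
Hence Theorem~\ref{thm:inclusion} remains true if $q=0$ is allowed, which gives the first assertion of Theorem~\ref{thm:spectrum}.

Let $(k,E)\in\Sigma$, and let $\varepsilon$ be so small that no other point of $\Sigma$ is within $2\varepsilon$ of it.
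For $s\in[0,1]$, consider the $q$-Hahn TASEP with parameters $sq$, $s\nu$ and $\mu$, or ASEP with parameter $sq$.
At $s=0$, Proposition~\ref{prop:free} gives an eigenvalue with momentum $k$ whose rescaled value is within $\varepsilon$ of $E$ for large $L$.
Follow this eigenvalue continuously in $s$.
If $L$ is large, then by Theorem~\ref{thm:inclusion} there is no $s$ at which its rescaled value is at distance exactly $\varepsilon$ from $E$.
So it is still within $\varepsilon$ of $E$ at $s=1$, which proves the second assertion.

Theorem~\ref{thm:gap} follows from Theorem~\ref{thm:spectrum} and Proposition~\ref{prop:lowest}.
\end{proof}

\section{Asymptotic analysis}\label{s:analysis}

In this section, we reduce Theorem~\ref{thm:inclusion} to four propositions.
It is enough to argue along subsequences, so we assume that the parameters and the density converge.
Constants $c,C>0$ do not depend on $L$.
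We fix exponents with
\begin{equation}\label{low}
\Re\lambda\ge-CL^{-3/2}
\end{equation}
and take $\psi$, $t$ and $Q$ from Proposition~\ref{prop:TQ}.

Let $\D$ be the open disc with diameter $[u_0,\alpha]$, where $u_0=-\alpha$ for the $q$-Hahn TASEP and $u_0=-1$ for ASEP.
Let $\Gamma$ be its boundary.
Compact subsets of $\D$ or of its exterior refer to the limiting disc.
The pole $1/\sigma$ of $\beta$ stays away from $\overline\D$, and
\begin{equation}\label{steep}
|\beta(u)|<\beta(\alpha)\quad\text{for }u\in\D,\qquad|G(u)|^{1/L}<G(\alpha)^{1/L}\quad\text{for }u\in\Gamma\setminus\{\alpha\}.
\end{equation}
The first inequality holds because $\beta$ maps $\D$ to the disc with diameter $[\beta(u_0),\beta(\alpha)]\subset[0,\infty)$.
For the $q$-Hahn TASEP, the second one holds because $F$ has positive coefficients.
For ASEP, $\Gamma$ is given by $u/(1+u)=\rho+\I y$ with $y\in\R\cup\{\infty\}$, and there $G=(\rho+\I y)^{-N}(1-\rho-\I y)^{N-L}$.

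\begin{proposition}\label{prop:apriori}
Under \eqref{low}, $t(u)\to1$ uniformly on compact subsets of $\D$.
For the $q$-Hahn TASEP, also $Q(w)\to1$ uniformly on compact subsets of $\{|w|<1/\alpha\}$.
\end{proposition}

\begin{definition}\label{def:admissible}
A sequence of factorizations
\begin{equation}\label{factor}
1-\frac{BG(u)}{\Theta(u)}=Y_+(u)Y_-(u)
\end{equation}
is \emph{admissible} if the following hold for a fixed neighbourhood $\mathcal N$ of $\Gamma$.
\begin{enumerate}
\item $\Theta$ is analytic and tends to $1$ uniformly on $\mathcal N$, and the constant $B$ satisfies $0<|B|G(\alpha)\le e^{o(L)}$.
\item $Y_+$ is analytic on $\mathcal N\cup\D^c$ with $Y_+(\infty)=1$, and its zeros are within distance $o(1)$ of $\D$.
\item $Y_-$ is analytic on $\mathcal N\cup\D$, and its zeros are within distance $o(1)$ of $\D^c$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:wronskian}
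If $\lambda\neq0$ satisfies \eqref{low}, then there is an admissible factorization with $Y_+(u)=Q(1/u)/Q(q/u)$ and $Y_-(0)=1$.
\end{proposition}

The function $L^{-1}\log G$ has a non-degenerate critical point at $\alpha$.
On a small fixed disc $U$ around $\alpha$, define the coordinate $\xi$ by $G(u)=G(\alpha)e^{L\xi^2/2}$ with $\xi\sim\sqrt A\log(u/\alpha)$.
It is real for real $u$.
Since $L^{-1}\log\Theta=o(1/L)$, there are a number $z=(1+o(1))BG(\alpha)$ and a coordinate $\zeta$ on $U$ such that
\begin{equation}\label{coordinate}
\frac{BG(u)}{\Theta(u)}=ze^{\zeta^2/2},\qquad\frac\zeta{\sqrt L}=\xi+o(1/L)\quad\text{uniformly on }U.
\end{equation}
Write $z=e^{r+\I\theta}$, so that $r_+=o(L)$.
Define $\cP$ and $\cH$ by requiring that the selected zeros in $U$ are the zeros of $Y_+$, counted with multiplicity.
For a function $\phi(v)$ analytic on $U$, define $\av\phi$ by \eqref{bracket} in the coordinate $\zeta$, with the integral restricted to $|y|\le\delta_0\sqrt L$ for a small fixed $\delta_0$.
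We write $a\approx b$ if $a-b=\O(|z|e^{-cL})$.
For polynomials in $\zeta$, the restriction of the integral makes only an error of this size.

\begin{proposition}\label{prop:factor}
For an admissible factorization and large $L$, we have $|\cP|=|\cH|$, and $\zeta_n=o(\sqrt L)$ uniformly in $n\in\cP\cup\cH$.
Moreover,
\[\log Y_+(u)\approx\av{\log(1-v/u)},\qquad Y_-(0)e^{\av{\log v}}\approx1.\]
The first relation holds uniformly for $u$ near $u_0$, and for $u$ at a positive distance from $\D\cup U$.
\end{proposition}

We substitute the first relation into \eqref{eigASEP}, or into \eqref{eigHahn} using $Q(w)=\prod_{i\ge0}Y_+(q^{-i}/w)$.
In the latter case, the errors are summable by the Schwarz lemma, since they vanish at $u=\infty$.
In both models, the result is
\begin{equation}\label{eigbracket}
\lambda\approx-\av V,\qquad e^{2\pi\I k/L}e^{\av{\log F}}\approx1,
\end{equation}
where the first relation is meant modulo $2\pi\I$ for the $q$-Hahn TASEP.

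\begin{proposition}\label{prop:expand}
Suppose that an admissible factorization with $Y_-(0)=1$ satisfies \eqref{eigbracket}.
If \eqref{low} holds, then $(r,\theta,\cP,\cH)$ converges along a subsequence.
If $(r,\theta,\cP,\cH)$ converges, then the limit is a state, and the pair $(k,E)$ given by \eqref{rescale} converges to the corresponding point of $\Sigma$.
\end{proposition}

Propositions~\ref{prop:wronskian}--\ref{prop:expand} together prove Theorem~\ref{thm:inclusion}.

\section{Smooth test functions}\label{s:test}

This section is devoted to the proof of Proposition~\ref{prop:apriori}.
Expectations and norms are taken with respect to $\pi$.
Let $\eta^{x,y}$ be obtained from $\eta$ by moving one particle from $x$ to $y$, and let
\[\cE(h)=\E\sum_x|h(\eta^{x,x+1})-h(\eta)|^2,\]
where only the possible moves are counted.
In both models, a move changes $\pi$ by a bounded factor.

We use the local limit theorem in the following form, see~\cite[Chapter VII]{Pet75}.
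Let $S_d$ be the sum of $d$ independent variables with law $f(m)x^m/F(x)$, where $x=\alpha(n/d)$.
Uniformly for $n/d$ in a compact subset of the range of densities,
\begin{equation}\label{llt}
\P(S_d=n)=\frac{1+\O(1/d)}{\sqrt{2\pi dA(n/d)}},\qquad\sup_m\P(S_{d'}=m)\le\frac C{\sqrt{d'}}\quad\text{for }d'\ge1.
\end{equation}
Let $\pi_{d,n}$ be the measure $\pi$ for $d$ sites and $n$ particles.
By \eqref{llt}, its density with respect to the product law above is at most $C\sqrt d$, and the density of its marginal on at most $d/2$ sites is at most $C$.
It also follows that
\begin{equation}\label{ratio}
\frac{Z_d(n+1)}{Z_d(n)}=\frac{1+\O(1/d)}{\alpha(n/d)}.
\end{equation}

\begin{lemma}\label{lemma:poincare}
Under $\pi_{d,n}$ on a segment, $\Var(h)\le C(d+n)^2\log(2d)\,\cE(h)$, where $\cE$ contains only the bonds inside the segment.
\end{lemma}

\begin{proof}
For ASEP, this follows from the fact that the symmetric exclusion process on the segment has gap $2-2\cos(\pi/d)$, see~\cite{CLR10}.
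For the $q$-Hahn TASEP, we use a martingale decomposition as in~\cite{LY93}.

The $q$-Pascal rule gives the urn scheme of~\cite{GO09},
\[\varphi_\mu(j|m+1)=(1-a_j)\varphi_\mu(j|m)+a_{j-1}\varphi_\mu(j-1|m),\qquad a_j=\frac{q^{m-j}(\mu-\nu q^j)}{1-\nu q^m}\in[0,1].\]
So one more particle at a site increases the number of leaving particles by $0$ or $1$, and the dynamics preserves the coordinatewise order.
Letting time tend to infinity, we see that $\pi_{l,s}$ and $\pi_{l,s+1}$ can be coupled so that they differ by a single particle.

Condition on $\eta_1,\dots,\eta_{i-1}$, let $s$ be the number of the remaining particles and let $l=d-i\ge1$.
The law $p$ of $\eta_i$ is proportional to $f(m)Z_l(s-m)$.
The first series in \eqref{series} gives
\[aZ_l(a)=l\sum_{j\ge1}\frac{1-\nu^j}{1-q^j}Z_l(a-j).\]
Hence $\sum_{m'\ge m}p(m')\le C(1+n/l)p(m)$, and Hardy's inequality yields
\[\Var_p(H)\le C(1+n/l)^2\sum_{m\ge1}p(m)|H(m)-H(m-1)|^2.\]
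Let $H(m)$ be the conditional mean of $h$ given also $\eta_i=m$.
By the coupling, $H(m)-H(m-1)$ is the conditional mean of $h(\eta)-h(\eta^{i,y})$ for a random $y>i$.
Further,
\[|h(\eta)-h(\eta^{i,y})|^2\le l\sum_{x=i}^{d-1}|h(\eta^{i,x})-h(\eta^{i,x+1})|^2.\]
The map $\eta\mapsto\eta^{i,x}$ is injective and changes $\pi$ by a bounded factor.
Thus the $i$th martingale increment of $h$ has variance at most $Cl(1+n/l)^2\cE(h)$.
Summation over $l$ proves the lemma.
\end{proof}

Fix $p\ge2$, let $p'=p/(p-1)$, and normalize $\|\psi\|_p=1$.
Constants may depend on $p$.
Let $\mathsf m(a)=|a|^{p/2-1}a$.

\begin{lemma}\label{lemma:dirichlet}
There is a function $h$ with $\|h-\mathsf m(\psi)\|_2\to0$ and $\cE(h)\le CL^{-3/2}$.
\end{lemma}

\begin{proof}
We use the uniform convexity inequality
\begin{equation}\label{convex}
|a|^p-|b|^p-p|b|^{p-2}\Re\left(\bar b(a-b)\right)\ge c|\mathsf m(a)-\mathsf m(b)|^2.
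\end{equation}
Let $h_0=\mathsf m(\psi)$.
For ASEP, \eqref{convex} gives $0=\E\mathcal L|\psi|^p\ge p\Re\lambda+c\,\cE(h_0)$, so we can take $h=h_0$.

For the $q$-Hahn TASEP, let $\eta'$ be the configuration after one step.
Apply \eqref{convex} with $a=\psi(\eta')$ and $b=e^\lambda\psi(\eta)=\E(a|\eta)$.
This yields $\E|h_0(\eta')-\mathsf m(e^\lambda)h_0(\eta)|^2\le C(1-e^{p\Re\lambda})$, that is,
\[\|P_\mu h_0-\mathsf m(e^\lambda)h_0\|_2^2+\E\Var(h_0(\eta')|\eta)\le CL^{-3/2}.\]
We take $h=P_\mu h_0/\mathsf m(e^\lambda)$.

For fixed $\eta$, let $v_x(\eta)$ be the variance of the conditional mean of $h_0(\eta')$ given $(j_x,j_{x+1})$.
The jumps are independent, and the pairs $\{x,x+1\}$ split into three families of disjoint pairs.
Hence $\sum_xv_x(\eta)\le3\Var(h_0(\eta')|\eta)$.
A step from $\eta$ conditioned on $(j_x,j_{x+1})=(1,0)$ leads to the same law as a step from $\eta^{x,x+1}$ conditioned on $(j_x,j_{x+1})=(0,0)$.
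By \eqref{defphi}, both conditions have probability at least $(\mu-\nu)(\mu;q)_\infty^2$.
Therefore
\[|P_\mu h_0(\eta)-P_\mu h_0(\eta^{x,x+1})|^2\le C\left(v_x(\eta)+v_x(\eta^{x,x+1})\right),\]
and the bound on $\cE(h)$ follows by summation.
\end{proof}

Let $K=\lfloor L^{3/10}\rfloor$ and $\ell=\lfloor L/(2K)\rfloor$.
These scales satisfy
\begin{equation}\label{scales}
\ell^2\log L\ll L^{3/2},\qquad K^2\log L\ll\ell.
\end{equation}
Divide the ring into $2K$ consecutive \emph{cells} of length $\ell$ or $\ell+1$, with particle numbers $n_1,\dots,n_{2K}$.
Cells $2i-1$ and $2i$ form the $i$th \emph{block}.
Let $s_i=n_{2i-1}+n_{2i}$ and $s_i'=n_{2i}+n_{2i+1}$, with cyclic indices.
Let $\Pi$ and $\Pi'$ be the conditional expectations given the vectors $s$ and $s'$.
Two neighbouring cells of lengths $d,d'$ with $a+b$ particles in total contain $a$ and $b$ particles with probability
\[\omega(a,b)=\frac{Z_d(a)Z_{d'}(b)}{Z_{d+d'}(a+b)}.\]

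\begin{lemma}\label{lemma:blocks}
Let $\|h\|_2\to1$ and $\cE(h)\le CL^{-3/2}$.
Then $\|h-\Pi h\|_2\to0$ and $\|h-\Pi'h\|_2\to0$.
For every $\delta>0$, the event $\mathcal B=\{\max_j|n_j/\ell-\rho|>\delta\}$ satisfies $\E(|h|^2;\mathcal B)\to0$.
\end{lemma}

\begin{proof}
\emph{Step 1: Bounded density.}
We show that $\E(|h|^2;\max_jn_j>C_1\ell)\to0$ for some $C_1$.
Only the $q$-Hahn TASEP needs an argument.
The numbers $c(m)=(m+1)f(m+1)/f(m)$ satisfy $c_0\le c(m)-m\le C$ with $c_0>0$.
This is because $c(m)>(m+1)(1-q^m)/(1-q^{m+1})\ge m$ and $c(m)-m\to1$.

Fix a cell $j$, and let $a_n=\E(|h|^2;n_j=n)$.
For a configuration $\eta$ of $N-1$ particles, put $W(\eta)=\prod_xf(\eta_x)/Z_L(N)$, and let $\eta^x$ be $\eta$ with a particle added at $x$.
Let $\sum^{(n)}$ run over such $\eta$ with $n-1$ particles in the cell.
Marking one particle inside or outside the cell gives
\begin{align*}
na_n&={\sum}^{(n)}W(\eta)\sum_{x\in\text{cell}}c(\eta_x)|h(\eta^x)|^2,\\
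(N-n+1)a_{n-1}&={\sum}^{(n)}W(\eta)\sum_{x\notin\text{cell}}c(\eta_x)|h(\eta^x)|^2.
\end{align*}
The coefficients $c(\eta_x)$ add up to at most $n+C\ell$ in the first line and to at least $N-n+c_0L/2$ in the second.
Hence there are $\vartheta<1$ and $C_1\ge2$ such that for $n\ge C_1\ell/2$,
\[a_n\le\vartheta a_{n-1}+C\varepsilon_n,\qquad\varepsilon_n={\sum}^{(n)}W(\eta)\max_{x,y}|h(\eta^x)-h(\eta^y)|^2.\]
By the Cauchy--Schwarz inequality along the ring, $\sum_n\varepsilon_n\le CL\cE(h)\le CL^{-1/2}$.
So $\sum_{n>C_1\ell}a_n\le C\vartheta^\ell+CL^{-1/2}$, and the sum of this bound over the $2K$ cells tends to $0$.

\emph{Step 2: Averaging in blocks.}
Given $s$, the blocks are independent, so Lemma~\ref{lemma:poincare} tensorizes over them.
We apply it when $\max_is_i\le2C_1\ell$ and get
\[\|h-\Pi h\|_2^2\le C\ell^2\log L\;\cE(h)+\E(|h|^2;\max_is_i>2C_1\ell)\to0.\]
The same holds for $\Pi'$.

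\emph{Step 3: Constant density.}
We may assume that $\delta$ is small.
By Step 2, it suffices to bound $\E(|\Pi h||\Pi'h|;\mathcal B)$.
Write $\pi(n)$, $\pi(s)$ and $\pi(s')$ for the laws of the three vectors.
Since $|\Pi h|\le C\pi(s)^{-1/2}$ and $|\Pi'h|\le C\pi(s')^{-1/2}$, this expectation is at most
\begin{equation}\label{HS}
C\sum_{n\in\mathcal B}\frac{\pi(n)}{\sqrt{\pi(s)\pi(s')}}=C\sum_{n\in\mathcal B}\prod_{j=1}^{2K}\omega(n_j,n_{j+1})^{1/2}.
\end{equation}
We always have $\omega\le1$.
If $(a+b)/(2\ell)$ is in a compact subset of the range of densities, then \eqref{llt} and the Chernoff bound give $\omega(a,b)\le Ce^{-c(a-b)^2/\ell}$.
This applies to all $j$ for which the interval between $n_j/\ell$ and $n_{j+1}/\ell$ meets $[\rho-\delta,\rho+\delta]$.
The average of the $n_j/\ell$ is $\rho+o(1)$, so on $\mathcal B$ the sum of $|n_j-n_{j+1}|$ over these $j$ is at least $\delta\ell/2$.
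By the Cauchy--Schwarz inequality, \eqref{HS} is at most $(CL)^{2K}e^{-c\delta^2\ell/K}$, which tends to $0$ by \eqref{scales}.
\end{proof}

For a function $g$ of $s$, let $\tau_ig$ be its value after one particle is moved from block $i$ to block $i+1$.
Let $\nabla_i=\tau_i-1$ and $\nabla_I=\prod_{i\in I}\nabla_i$.
Let $\check\psi$ be the image of $\psi$ under the reflection of the ring.

\begin{lemma}\label{lemma:test}
For every small $\delta>0$, there is a function $g$ of $s$ which vanishes unless $|s_i/(2\ell)-\rho|\le\delta$ for all $i$, and which satisfies
\[\E(g\check\psi)\to1,\qquad\|\nabla_Ig\|_{p'}\le(C\ell^{-1/2})^{|I|}\quad\text{for all }I\subset\{1,\dots,K\}.\]
\end{lemma}

\begin{proof}
Reflection changes $\cE$ by a bounded factor, so Lemmas~\ref{lemma:dirichlet} and~\ref{lemma:blocks} apply to $\check\psi$.
Let $g_0=|\check\psi|^{p-2}\overline{\check\psi}$, which has $\|g_0\|_{p'}=1$.
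For $a\ge1$, the Mazur map $h\mapsto|h|^{2/a-1}h$ from $L^2$ to $L^a$ is uniformly continuous on bounded sets, with a modulus that does not depend on the measure.
Hence $\|\check\psi-\Pi\check\psi\|_p\to0$ and $\|g_0-\Pi'g_0\|_{p'}\to0$.

Let $\chi$ be a Lipschitz function with values in $[0,1]$ which equals $1$ within distance $\delta/2$ of $\rho$ and vanishes beyond distance $\delta$.
Define
\[g=\Pi\Big(g_1\prod_j\chi(n_j/\ell)\Big),\qquad g_1=\Pi'g_0.\]
Then $\E(g\check\psi)=\E(|\check\psi|^p\prod_j\chi(n_j/\ell))+o(1)\to1$ by Lemma~\ref{lemma:blocks}.
With $\wt\omega(a,b)=\omega(a,b)\chi(a/\ell)\chi(b/\ell)$, we have
\[g(s)=\sum_{n:\,n_{2i-1}+n_{2i}=s_i}g_1(s')\prod_i\wt\omega(n_{2i-1},n_{2i}).\]
Moving a particle from cell $2i$ to cell $2i+1$ does not change $s'$.
So $\tau_i$ acts on this sum by lowering the second argument of the $i$th factor and raising the first argument of the next factor.
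Consequently, $\nabla_Ig$ is a sum of $3^{|I|}$ expressions of the same form in which at least $|I|$ differences fall on the factors $\wt\omega$, at most one on each argument.

Let $a/\ell$ and $b/\ell$ be within $2\delta$ of $\rho$, and put $\Delta=(|a-b|+\sqrt\ell)/\ell$.
By \eqref{ratio}, the ratios $\omega(a+1,b)/\omega(a,b)$ and $\omega(a,b-1)/\omega(a,b)$ are $1+\O(\Delta)$.
The ratio $\omega(a+1,b-1)/\omega(a,b)$ is their product times $1+\O(1/\ell)$.
Thus the first differences of $\wt\omega$ are $\O(\Delta\omega)$ and the mixed difference is $\O(\Delta^2\omega)$.
By \eqref{llt}, $\omega(a,b)\le C\ell^{-1/2}e^{-c(a-b)^2/\ell}$ in this range, so all moments of $\sqrt\ell\Delta$ over this range are bounded.
H\"older's inequality and the conditional independence of the blocks now give
\[|\nabla_Ig|\le(C\ell^{-1/2})^{|I|}\left(\Pi|g_1|^{p'}\right)^{1/p'}.\]
This proves the lemma, since $\|g_1\|_{p'}\le1$.
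\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
Let $O$ be $(1-\sigma u)^{-L}T(u)$, or the matrix $P_w$ defined by \eqref{defphi} with a complex $w$ in place of $\mu$.
The transpose of $O$ with respect to the bilinear form $\E(g\psi)$ is the mirror image of $O$.
For $P_w$, this holds because $f(m)\varphi_w(j|m)$ is a function of $j$ times a function of $m-j$.
For $T(u)$, it follows from $f(m-1)w_u(1,0|m-1)=-uf(m)w_u(0,1|m)$, since the two types of vertices occur equally often.

Let $\Lambda$ be the eigenvalue of $O$ on $\psi$.
It is $t(u)$ in the first case, and it is $Q(w)/Q(\nu)$ in the second case by \eqref{PQ} below.
Then
\[|\Lambda-1|\,|\E(g\check\psi)|=|\E((Og-g)\check\psi)|\le\|Og-g\|_{p'}.\]
It suffices to show that the right-hand side tends to $0$ when $p$ is large and $\delta$ is small.
In both cases, we reduce this to
\begin{equation}\label{sumI}
\sum_{I\neq\emptyset}C^{|I|}\|\nabla_Ig\|_{p'}\le(1+C'\ell^{-1/2})^K-1\to0,
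\end{equation}
which holds by \eqref{scales}.
On the support of $\nabla_Ig$, all block densities are within $2\delta$ of $\rho$.

\emph{Step 1: The matrix $P_w$.}
Let $|w|\le w_0$ with $1<w_0<1/\alpha$.
Choose $p$ and $\delta$ so that $\vartheta=w_0^{p'}\alpha_+<1$, where $\alpha_+=\alpha(\rho+2\delta)$.
Let $x_i$ be the last site of block $i$.
Only the jumps from these sites change $s$, and $\sum_j\varphi_w(j|m)=1$.
Summation by parts gives
\[P_wg-g=\sum_{I\neq\emptyset}\ \sum_{j\in\Z_{\ge0}^I}\ \prod_{i\in I}\Phi(j_i|\eta_{x_i})\cdot\Big(\prod_{i\in I}\tau_i^{j_i}\Big)\nabla_Ig,\qquad\Phi(j|m)=\sum_{j'>j}\varphi_w(j'|m).\]
By \eqref{defphi}, $|\Phi(j|m)|\le Cw_0^m$, and $\Phi(j|m)=0$ for $j\ge m$.
In the $p'$th moment of the term $(I,j)$, we change variables by moving $j_i$ particles from $x_i$ to $x_i+1$ for each $i\in I$.
This changes $\pi$ by a factor of at most $C^{|I|}$, so the moment is at most
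\[C^{|I|}\,\E\Big(|\nabla_Ig|^{p'}\prod_{i\in I}w_0^{p'(\eta_{x_i}+j_i)}\mathbf 1(\eta_{x_i+1}\ge j_i)\Big).\]
Given $s$, the blocks are independent.
By \eqref{llt}, the two end sites of a block contain $a$ and $b$ particles with conditional probability at most $C\alpha_+^{a+b}$.
So the moment is at most $C^{|I|}\vartheta^{\sum j_i}\|\nabla_Ig\|_{p'}^{p'}$.
Summing the norms over $j$ leads to \eqref{sumI}.
Hence $Q(w)/Q(\nu)\to1$ uniformly for $|w|\le w_0$, and the case $w=0$ shows that $Q(\nu)\to1$.

\emph{Step 2: The transfer matrix.}
Let $u$ be in a compact subset of $\D$.
By \eqref{steep}, we can choose $p$, $\delta$ and $\vartheta<1$ so that
\begin{equation}\label{choice}
\max\left(|\beta(u)|,|\beta(u)|^{p'}\right)\frac{F(qx)}{F(x)}\le\vartheta\qquad\text{for }x\in[\alpha(\rho-2\delta),\alpha(\rho+2\delta)].
\end{equation}
Here $F(qx)/F(x)$ is the mean of $q^{\eta_1}$ under the product law with fugacity $x$.

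The matrix $w_u(b,b'|m)/(1-\sigma u)$ has row sums $1$, and its entry $(b,1)$ is $(1-q^m)/(1-\sigma u)+b\beta(u)q^m$.
Hence the product of these matrices over block $i$, of length $d$, has row sums $1$, and its entry $(b,1)$ is $A_i+b\kappa_i$ with
\[\kappa_i=\beta(u)^dq^{s_i},\qquad|A_i|\le C\sum_{l=0}^{d-1}|\beta(u)|^lq^{m_l}.\]
Here $m_l$ is the number of particles on the last $l$ sites of the block.
Suppose that the density of the block is within $2\delta$ of $\rho$.
Then \eqref{choice} and Jensen's inequality give $|\kappa_i|\le\vartheta^d$.
By comparison with the product law, the conditional $p'$th moment of the $l$th summand is at most $C\vartheta^l$ for $l\le d/2$ and at most $C\sqrt d\,\vartheta^l$ otherwise.
So $\E(|A_i|^{p'}\,|\,s)\le C$.

Since $g$ depends only on $s$, the sum defining $Og$ reduces to a sum over the variables $b_x$ at the $K$ block boundaries.
If all $\kappa_i$ are replaced by $0$, this sum becomes
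\[\sum_I\prod_{i\in I}A_i\cdot\nabla_Ig.\]
The $L^{p'}$ distance of this function from $g$ is bounded by \eqref{sumI}, by the conditional independence of the blocks.
The terms which contain some $\kappa_i$ have total norm at most $C^K\vartheta^\ell$, because $\|\prod_{i\in I}\tau_i\,g\|_{p'}\le\sum_{I'\subset I}\|\nabla_{I'}g\|_{p'}\le C$.
This tends to $0$ by \eqref{scales}.
\end{proof}

\section{Proofs of propositions}\label{s:prop}

\begin{proof}[Proof of Proposition~\ref{prop:TQ}]
\emph{Step 1: Baxter's equation.}
Consider the $q$-Hahn TASEP.
The matrix $u^NP_{1/u}$ maps the function $\prod_xz_x^{\eta_x}$ to $\prod_xH_{\eta_x}(u;z_x,z_{x+1})$, where by the $q$-Binomial theorem
\[H(s)=H(s;u):=\sum_mf(m)H_m(u;y,z)s^m=\frac{(ys;q)_\infty(\nu uzs;q)_\infty}{(uys;q)_\infty(zs;q)_\infty}.\]
Applying $T(u)$ gives the trace of the product over the sites of the $2\times2$ matrices $w_u(b,b'|m)H_{m+b-b'}$.
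Their generating function with weights $f(m)s^m$ is
\[\mathcal M=\begin{pmatrix}H(qs)-uH(s)&s(H(s)-\nu H(qs))\\ \frac us(H(qs)-H(s))&H(s)-\nu uH(qs)\end{pmatrix}.\]
Using $(1-ys)(1-\nu uzs)H(qs)=(1-uys)(1-zs)H(s)$, one checks that
\[\begin{pmatrix}1&0\\-uy&1\end{pmatrix}\mathcal M\begin{pmatrix}1&0\\uz&1\end{pmatrix}
=\begin{pmatrix}(1-u)H(qs;u/q)&*\\0&(1-\nu u)H(s;qu)\end{pmatrix}.\]
The outer matrices do not depend on $s$, and they cancel between neighbouring sites.
The functions $\prod_xz_x^{\eta_x}$ span the whole space.
Hence, with $w=1/u$,
\begin{equation}\label{TQop}
w^LT(1/w)P_w=(w-1)^LP_{qw}+q^N(w-\nu)^LP_{w/q}.
\end{equation}

The matrix $P_w$ is a polynomial in $w$ of degree at most $N$, and the constant term of $w^LT(1/w)$ is the scalar $(-1)^L(1+q^N\nu^L)$.
Comparing the coefficients of $w^j$ in \eqref{TQop} for $1\le j\le N$ expresses the $j$th coefficient of $P_w$ through the earlier ones, after division by $(1-q^j)(1-\nu^Lq^{N-j})$.
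Thus $P_w=\mathbf Q(w)P_0$, where $\mathbf Q(0)$ is the identity and the coefficients of $\mathbf Q$ are polynomials in those of $T$.
Since $P_\nu$ is the identity, $P_0$ is invertible.
So $\mathbf Q$ satisfies \eqref{TQop} and
\begin{equation}\label{PQ}
P_w=\mathbf Q(w)\mathbf Q(\nu)^{-1}.
\end{equation}
In particular, $P_\mu$ and $S=P_1$ commute with all $T(u)$.
A common eigenvector of these matrices satisfies \eqref{TQ} and \eqref{eigHahn}.

\emph{Step 2: ASEP.}
Equation \eqref{TQop} for $\mathbf Q$ is an identity between rational functions of $\nu$ whose denominators do not vanish at $\nu=1/q$.
For this value, replacing $u$ by $-qu$ gives the weights of ASEP.
They do not lead out of the set of exclusion configurations, so \eqref{TQ} follows for every common eigenvector of the $T(u)$.

For ASEP, the normalized weights set $b_x=\eta_x$ with two exceptions.
If $(b_{x-1},\eta_x)=(1,0)$, then $b_x=1$ with weight $\beta(u)$, and if $(b_{x-1},\eta_x)=(0,1)$, then $b_x=0$ with weight $q\beta(u)$.
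Without exceptions the configuration is shifted, and a single exception exchanges $\eta_{x-1}$ and $\eta_x$ before the shift.
Hence near $u=-1$,
\[(1+qu)^{-L}T(u)=S\left(1+\beta(u)\mathcal L+\O(\beta(u)^2)\right).\]
So $S$ and $\mathcal L$ commute with all $T(u)$, and their eigenvalues are $t(-1)$ and $(1-q)t'(-1)/t(-1)$.
As $\kappa$ vanishes to order $L$ at $-1$, \eqref{TQ} gives \eqref{eigASEP}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:wronskian}]
\emph{Step 1: A second solution.}
We look for an analytic solution of
\begin{equation}\label{TR}
R(u)=t(u)R(qu)-\kappa(u)R(q^2u),\qquad R(0)=1.
\end{equation}
In terms of $D(u)=R(u)-R(qu)$, the equation reads
\[D(u)=(t(u)-\kappa(u)-1)\Big(1+\sum_{i\ge1}D(q^iu)\Big)+\kappa(u)D(qu).\]
On $(1-\delta)\D$, we have $t\to1$ by Proposition~\ref{prop:apriori}.
Also $\kappa\to0$ there, by \eqref{steep} and Jensen's inequality $q^\rho\le1/\beta(\alpha)$.
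The function $t-\kappa-1$ vanishes at $0$, because $T(0)=1+q^N$.
So the right-hand side is a contraction in the norm $\sup|D(u)/u|$, and its unique fixed point has norm $o(1)$.
Thus $R\to1$ on compact subsets of $\D$.
By \eqref{TR}, $R$ extends analytically to a fixed neighbourhood of $\overline\D$.

\emph{Step 2: The exterior.}
We claim that $Q(1/u)\to1$ uniformly at any positive distance from $\D$.
For the $q$-Hahn TASEP, this is part of Proposition~\ref{prop:apriori}.
For ASEP, exchange particles with holes and reflect the ring.
This maps $\psi$ to an eigenvector of ASEP with $L-N$ particles, with the same $\lambda$ and with fugacity $1/\alpha$.
Denote the objects of this system by a tilde.
By \eqref{weights},
\[w_u(b,b'|m)=(-1)^{b-b'}q^mu\,w_{1/(qu)}(b',b|1-m).\]
Hence $\wt t(w)=t(u)/\kappa(u)$ and $\wt\kappa(w)=1/\kappa(u)$ for $u=1/(qw)$.
With this substitution, \eqref{TQ} says that $Q$ solves \eqref{TR} for the new system.
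So $Q=\wt R\to1$ on compact subsets of $\wt\D$.
The map $w\mapsto1/w$ takes $\wt\D$ to the exterior of $\D$, which proves the claim.

\emph{Step 3: The Wronskian.}
Let $\Theta(u)=Q(q/u)R(qu)$.
Since $q$ is bounded away from $1$, Steps 1 and 2 show that $\Theta\to1$ on a fixed neighbourhood of $\Gamma$.
By \eqref{TQ} and \eqref{TR}, the function $W(u)=\Theta(u)-Q(1/u)R(u)$ satisfies $W(u)=\kappa(u)W(qu)$.
Hence $W/G$ is invariant under $u\mapsto qu$.
It is analytic at $0$, so it is a constant $B$.
This is \eqref{factor} with
\[Y_+(u)=\frac{Q(1/u)}{Q(q/u)},\qquad Y_-(u)=\frac{R(u)}{R(qu)}.\]
Conditions 2 and 3 of Definition~\ref{def:admissible} follow from Steps 1 and 2.
If $B=0$, then $Y_+=1/Y_-$ extends to a bounded entire function.
Then $Q=1$ and $\lambda=0$, which is excluded.

Suppose finally that $|B|G(\alpha)\ge e^{cL}$ along a subsequence.
Then $|Q(1/u)R(u)|\ge e^{cL/2}$ on a fixed disc around $\alpha$, so $L^{-1}\log|Q(1/u)|$ is harmonic there.
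It is bounded from above, because $Q$ has degree at most $N$ and is bounded near $0$.
It tends to $0$ on the part of the disc outside $\overline\D$, hence on the whole disc by Harnack's inequality and unique continuation.
This contradicts $R\to1$ inside $\D$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:factor}]
Let $Y=Y_+Y_-$.
The circle $\Gamma$ is tangent to $\{\Re\xi=0\}$ at $\alpha$.
By \eqref{steep}, we can modify it inside $U$ to a curve $\Gamma'$ which contains the segment $\{\zeta=\I y:|y|\le\delta_0\sqrt L\}$, such that $Y\approx1$ in a fixed neighbourhood of the rest of $\Gamma'$.
If $z\in[1,\infty)$, we shift the segment slightly to avoid the zeros and use the second form of \eqref{bracket}.

The zeros of $Y$ in $U$ satisfy $\Re(\zeta^2/L)=-2r/L\ge-o(1)$.
So they are within $o(1)$ of the two quadrants $|\Re\xi|\ge|\Im\xi|$.
Apart from the point $\alpha$, the right quadrant is outside $\overline\D$ and the left one is inside $\D$.
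By admissibility, $\zeta_n=o(\sqrt L)$ for $n\in\cP\cup\cH$.
There are no other zeros of $Y_+$ outside $\Gamma'$ or of $Y_-$ inside $\Gamma'$.

Deform $\Gamma'$ near $\alpha$ outwards to a curve $\Gamma_+$ which encloses all zeros of $Y_+$, and inwards to a curve $\Gamma_-$ which encloses no zero of $Y_-$.
Then $\log Y_+$ is analytic outside $\Gamma_+$ and vanishes at $\infty$, and $\log Y_-$ is analytic inside $\Gamma_-$.
For $\phi$ analytic near $\Gamma'$, let
\[[\phi]=\frac1{2\pi\I}\sum_\pm\oint_{\Gamma_\pm}\phi\,\d\log Y_\pm=-\frac1{2\pi\I}\sum_\pm\oint_{\Gamma_\pm}\phi'(v)\log Y_\pm(v)\,\d v.\]
Moving both contours back to $\Gamma'$ in the first expression, collecting the residues and integrating by parts on the segment shows that $[\phi]\approx\av\phi$.
Since $[1]=0$, we get $|\cP|=|\cH|$.
Cauchy's formula in the second expression gives
\begin{align*}
[\log(1-v/u)]&=\log Y_+(u)&&\text{for $u$ outside $\Gamma_+$},\\
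[\log(1-u/v)]&=\log Y_-(0)-\log Y_-(u)&&\text{for $u$ inside $\Gamma_-$}.
\end{align*}
The contours can be pushed by a fixed amount to either side of $u_0$.
So both formulas hold near $u_0$ with $\av\cdot$ in place of $[\cdot]$, up to $\O(|z|e^{-cL})$.
It remains to subtract them at $u=u_0$ and to use $Y(u_0)\approx1$, $(1-v/u_0)/(1-u_0/v)=v/|u_0|$ and $\av1=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:expand}]
Regard $v$ as a fugacity.
The derivatives of $L^{-1}\log G$ and of $V$ with respect to $\log v$ are $\rho(v)-\rho$ and $J(\rho(v))$.
This gives the Taylor expansions
\begin{align*}
\log v&=\log\alpha+A^{-1/2}\xi+a_2\xi^2+\O(\xi^3),\\
V(v)-J\log v&=\text{const}+\frac{J'}2\xi^2+\frac{\sqrt AJ''}6\xi^3+\O(\xi^4),
\end{align*}
with $a_2$ real.
By \eqref{coordinate}, replacing $\xi$ by $\zeta/\sqrt L$ changes each coefficient by $o(1/L)$.

If $\phi(\zeta)=\O(|\zeta|^j)$ and $\phi'(\zeta)=\O(|\zeta|^{j-1})$ with $j\ge1$, then by \eqref{bracket},
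\[|\av\phi|\le C\Big({\sum}^*|\zeta_n|^j+(1+r_+)^{1+j/2}\Big).\]
With $M$ from Lemma~\ref{lemma:coercive}, this is $\O(M)$ for $j\le3$.
It is $o(M\sqrt L)$ for $j=4$, because $\zeta_n=o(\sqrt L)$ and $r_+=o(L)$.
Hence
\begin{align}
\av{\log v}&=\frac{\av\zeta}{\sqrt{AL}}+a_2\frac{\av{\zeta^2}}L+\O(ML^{-3/2}),\label{explog}\\
\av V&=J\av{\log v}+J'\frac{\av{\zeta^2}}{2L}+\sqrt AJ''\frac{\av{\zeta^3}}{6L^{3/2}}+o(ML^{-3/2}).\label{expV}
\end{align}

Assume \eqref{low}.
The number $\av{\zeta^2}$ is purely imaginary, and $\Re\av{\log v}\approx0$ by Proposition~\ref{prop:factor}.
Taking real parts in \eqref{explog}--\eqref{expV} and using \eqref{eigbracket} and $J''<0$, we get
\[\Re\av\zeta=\O(M/L),\qquad-\Re\av{\zeta^3}\le C+o(M).\]
If $\cP=\emptyset$ and $r\le0$, then $M=1$.
Otherwise $|r|=o(L)$, since $r_+=o(L)$ and $2|r|\le|\zeta_n|^2$.
Then Lemma~\ref{lemma:coercive} gives $cM\le C+o(M)$.
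So $M$ is bounded in all cases.

This bounds $r$ from above and leaves finitely many choices for $\cP$ and $\cH$.
It also bounds $r$ from below unless $\cP=\emptyset$.
If $\cP=\emptyset$ and $z\to0$, then \eqref{bracket} gives $\av{\log v}=(1+o(1))z/\sqrt{2\pi AL}$.
This contradicts $e^{\av{\log v}}=1+\O(|z|e^{-cL})$.
The first claim follows.

Suppose now that $(r,\theta,\cP,\cH)$ converges.
By \eqref{explog}, $\av{\log v}\to0$.
Hence $\av{\log v}\approx0$ by Proposition~\ref{prop:factor}, and \eqref{explog} yields $\av\zeta\to0$.
So the limit is a state.
Let $(k_0,E_0)$ be its point in $\Sigma$.
Then $\av{\zeta^2}=-4\pi\I k_0$ for large $L$, and $\av{\zeta^3}\to6E_0$.
Since $\log F=\rho\log v+\xi^2/2+\text{const}$, we have $\av{\log F}=-2\pi\I k_0/L+o(1/L)$.
Thus \eqref{eigbracket} gives $k=k_0$, and together with \eqref{expV} it gives $E\to E_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:free}]
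Here $F(u)=1/(1-u)$ or $F(u)=1+u$.

\emph{Step 1: The roots.}
Fix a state.
Let $z$ vary in a small neighbourhood of its value, using $\sqrt{z-1}$ as the variable near $1$, and follow the selected zeros continuously.
Take $\Theta=1$ and $B=z/G(\alpha)$.
Let $u_1,u_2,\dots$ be the zeros of $u^N-BF(u)^L$ which either lie in $\D\setminus U$, or lie in $U$ and are selected.
By the argument principle on $\Gamma'$, their number is $N+\av1=N$ for large $L$.
Set
\[Q(w)=\prod_{i=1}^N(1-wu_i),\qquad Y_+(u)=Q(1/u),\qquad Y_-(u)=\frac{u^N-BF(u)^L}{\prod_i(u-u_i)}.\]
This factorization is admissible.
By Proposition~\ref{prop:factor} and \eqref{explog}, the analytic function $\sqrt{AL}\,(1-Y_-(0))$ of our variable converges locally uniformly to $\av\zeta$.
The limit vanishes at the given state and is not identically zero.
By Hurwitz's theorem, we can choose $z$ converging to its value at the state so that $Y_-(0)=1$, that is,
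\begin{equation}\label{product}
\prod_iu_i=(-1)^{N-1}B.
\end{equation}
By Proposition~\ref{prop:expand}, it remains to find an eigenvector whose eigenvalues are given by \eqref{eigHahn} or \eqref{eigASEP} with this $Q$.

\emph{Step 2: The eigenvector.}
We use the usual determinantal Bethe vector, in a form which allows multiple roots.
In the $N$-dimensional algebra $\mathbb C[u]/\prod_i(u-u_i)$, the elements $u$ and $F=F(u)$ are invertible and $u^NF^{-L}=B$.
For $x\in\Z^N$, let $\Psi(x)$ be the determinant of the $N$ vectors $u^jF^{-x_j}$, $j=1,\dots,N$, in a fixed basis.
Multiplication by $\phi(u)$ has determinant $\prod_i\phi(u_i)$.
Hence \eqref{product} implies $\Psi(x_2,\dots,x_N,x_1+L)=\Psi(x)$.
So $\Psi$, evaluated at the ordered particle positions, is a function of the configuration on the ring.
Further, $S\Psi=\prod_iF(u_i)^{-1}\Psi$, as required.
The function $\Psi$ is non-zero at $x=(1,\dots,1)$ for the $q$-Hahn TASEP and at $x=(1,\dots,N)$ for TASEP, because both $u$ and $u/(1+u)$ generate the algebra.

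For TASEP, the difference $\Psi(\dots,x_j+1,\dots)-\Psi(x)$ is obtained by multiplying the $j$th vector by $-u/(1+u)$.
If the jump is blocked, the new vector is proportional to the cyclically next one, and the difference vanishes.
Hence $\mathcal L\Psi=-\sum_i\frac{u_i}{1+u_i}\Psi$, which is \eqref{eigASEP}.

For the $q$-Hahn TASEP with $q=\nu=0$, at least $j$ of the $m$ particles at a site leave it with probability $\mu^j$ for $j\le m$.
The vectors of these particles have the form $a,ua,\dots,u^{m-1}a$.
Let $\Omega_j$ be their exterior product after the last $j$ of them are multiplied by $-u$.
A jump of $j$ particles multiplies the last $j$ vectors by $1-u$, which gives $\Omega_0+\dots+\Omega_j$.
The mean of this is $\sum_j\mu^j\Omega_j$, which is also the result of multiplying all $m$ vectors by $1-\mu u$.
The sites act independently, so $P_\mu\Psi=\prod_i(1-\mu u_i)\Psi$.
This is \eqref{eigHahn}, and the proof is complete.
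\end{proof}

\end{document}
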